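\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand\PSL{\mathrm{PSL}_2\mathbb{C}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\cW{\mathcal{W}}
\newcommand\cU{\mathcal{U}}
\newcommand\cM{\mathcal{M}}
\newcommand\cV{\mathcal{V}}
\newcommand\cC{\mathcal{C}}
\newcommand\OO{\mathrm{O}}
\DeclareMathOperator{\Ei}{Ei}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Holonomy beyond the trace formula bound]{Equidistribution of holonomy beyond the trace formula bound\\ on compact hyperbolic 3-manifolds}
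\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The trace formula counts the closed geodesics of length up to $L$ and holonomy in a given interval on a compact hyperbolic 3-manifold with error $\OO(e^{5L/3})$. We lower the exponent to $88/53+\epsilon$, uniformly in the interval and for every such manifold, arithmetic or not. Holonomy therefore equidistributes in intervals shorter than $e^{-L/3}$. The main step is a power saving over the trace formula bound for holonomy character sums, on average over the frequency. An arithmetic example shows that no exponent below $3/2$ is possible in general.
\end{abstract}

\maketitle

\section{Introduction and Background}

\subsection{Counting by length and holonomy}

Let $\Gamma$ be a discrete, co-compact, torsion-free subgroup of $G=\PSL$. Up to sign, each $\gamma\neq1$ in $\Gamma$ has eigenvalues $e^{\pm(\ell(\gamma)+i\hol(\gamma))/2}$, where $\ell(\gamma)>0$ and $\hol(\gamma)\in\R/2\pi\Z$ are the length and holonomy of the associated closed geodesic. For an interval $I\subseteq\R/2\pi\Z$, let $\pi_\Gamma(L,I)$ be the number of primitive conjugacy classes with $\ell(\gamma)\le L$ and $\hol(\gamma)\in I$. Write $1-\nu_j^2$, with $0<\nu_j<1$, for the Laplace eigenvalues of $\Gamma\backslash\mathbb{H}^3$ in $(0,1)$, and put
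\[
\Ei_\Gamma(L)=\int_2^L\Big(e^{2t}+\sum_je^{(1+\nu_j)t}\Big)\frac{dt}{t}.
\]

When $I$ is the whole circle, Sarnak proved that $\pi_\Gamma(L,I)=\Ei_\Gamma(L)+\OO(e^{(5/3+\epsilon)L})$ \cite{Sar83}. Equidistribution of holonomy is due to Sarnak and Wakayama \cite{SW99}. Margulis, Mohammadi, and Oh obtained an unspecified power saving for a larger class of groups \cite{MMO14}. Dever and Mili\'cevi\'c then recovered Sarnak's exponent uniformly in $I$ \cite{DM23}:
\begin{equation}\label{DM-count}
\pi_\Gamma(L,I)=\frac{|I|}{2\pi}\Ei_\Gamma(L)+\OO_\Gamma\big(e^{5L/3}\big).
\end{equation}
With fixed smooth cutoffs the error drops to $\OO(e^L)$, and Dever showed that at this scale it has a limiting distribution and can be biased \cite{Dev22}. The much larger error in \eqref{DM-count} comes from the high frequencies in the two sharp cutoffs, whose spectral contributions are estimated in absolute value. We show that these contributions always cancel.

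\begin{theorem}\label{main}
Let $\Gamma<\PSL$ be discrete, co-compact, and torsion-free. For every $\epsilon>0$, $L\ge2$, and interval $I\subseteq\R/2\pi\Z$,
\[
\pi_\Gamma(L,I)=\frac{|I|}{2\pi}\Ei_\Gamma(L)+\OO_{\Gamma,\epsilon}\big(e^{(\frac{88}{53}+\epsilon)L}\big).
\]
\end{theorem}

Here $\frac{88}{53}=\frac53-\frac1{159}$. The implied constant does not depend on $I$, so the interval may shrink faster than the rate $e^{-L/3}$ at which \eqref{DM-count} stops giving an asymptotic.

\begin{cor}\label{shrinking}
For every $\delta>0$, we have $\pi_\Gamma(L,I)\sim\frac{|I|}{2\pi}\frac{e^{2L}}{2L}$ as $L\to\infty$, uniformly over intervals with $|I|\ge e^{-(\frac{18}{53}-\delta)L}$.
\end{cor}

To describe the cancellation, fix a smooth function $W$ supported in $[-1,1]$. For $L\ge2$, $s\in\R$, and $p\in\Z$, define the character sum
\begin{equation}\label{S-def}
S_L(s,p)=\sum_{[\gamma]\ne1}\ell(\gamma_0)\,W(\ell(\gamma)-L)\,e^{is\ell(\gamma)+ip\hol(\gamma)},
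\end{equation}
where $\gamma_0$ is the primitive element of which $\gamma$ is a positive power. Set $X=e^L$. If $|s|+|p|\asymp T$ and $T\ge X^\epsilon$, the trace formula gives $S_L(s,p)\ll XT^2$. The frequencies responsible for the exponent $5/3$ have size $T\approx X^{1/3}$, and we save a power in a range around this point.

\begin{theorem}\label{moment}
Let $X^{5/16}\le T\le X^{7/20}$ and $K=(T^{16}/X^5)^{1/23}$. Uniformly for $|s_0|,|p_0|\le2T$,
\[
\frac1T\sum_{T\le|p|\le2T}|S_L(s_0,p)|^4+\frac1T\int_{T\le|s|\le2T}|S_L(s,p_0)|^4\,ds\ll_{\Gamma,W,\epsilon}X^\epsilon\Big(\frac{XT^2}{K}\Big)^4.
\]
\end{theorem}

The first average is the one that controls a sharp cutoff in holonomy. It concerns representations of weight $|p|\asymp T$, none of which enters a count by length alone.

We do not determine the best exponent in Theorem \ref{main}. Section \ref{example} shows that it is at least $3/2$ for some $\Gamma$. In particular, an error term that is uniform in $I$ cannot in general reach the scale $e^L$ of the bias in \cite{Dev22}.

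\subsection{Related work on error terms}

In the length aspect, the exponent $5/3$ has been lowered for the Picard and Bianchi groups \cite{BCCFL19,BF20}. Li and Qi recently obtained $36/23+\epsilon$ for Bianchi groups of class number one \cite{LQ26}, by proving a hypothesis assumed in \cite{Koy01,BBCL22}. These groups have cusps, and the proofs use the Kuznetsov formula and $L$-functions. (An exponent $3/2$ announced for co-compact groups in \cite{Avd18} was corrected in an erratum.) Dever and Mili\'cevi\'c raise the problem of improving \eqref{DM-count} in the arithmetic case \cite[\S1.1]{DM23}. We know of no earlier improvement of the exponent in \eqref{DM-count} that is uniform in $I$, for any lattice.

Our argument draws on several existing ideas. The passage from closed geodesics to lattice elements through flow boxes goes back to Margulis; see \cite{MMO14}. Dyatlov and Zahl \cite{DZ16} and Cohen and Dyatlov \cite{CD26} use fourth moments to study the phase $\log|x-y|$, which is also the phase that appears here. Its nonlinearity is essential in \cite{CD26} and in the work of Bourgain and Dyatlov \cite{BD17}, as it is for us. Our $L^4$ estimate is a complex version of the Carleson--Sj\"olin theorem \cite{CS72}, proved by H\"ormander's method \cite{Hor73}. Finally, the trace \eqref{Theta-def} is modeled on the out-of-time-order correlators of quantum chaos; see \cite{GJW22}.

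\subsection{Overview}

Smoothing both cutoffs at scale $1/T$ costs $X^2/T$, and balancing this against $XT^2$ gives $X^{5/3}$. On the spectral side, $S_L(s,p)/X$ is a weighted sum of $\OO(T^2)$ numbers $e^{irL}$, where $r$ is a spectral parameter. We must show that these numbers do not align when $L\approx3\log T$. In the related model of quantum cat maps such alignment does occur at logarithmic times \cite{BDB00}, so we work instead on the geometric side.

In Section \ref{factor}, we cut each closed geodesic into four arcs. This writes $\gamma$ as a product $wumv$, in which the arcs $w$ and $m$ have length about $\log T$. In Section \ref{cancel}, we apply the Cauchy--Schwarz inequality once at each end of $m$. This removes $m$ and replaces the sums over $u$ and $v$ by two matrices indexed by the arcs $w$. What remains is the trace of an alternating product of four such matrices. Bounding it by operator norms recovers exactly $XT^2$.

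The saving comes from the fact that the $u$-matrix only connects arcs that nearly agree at one end, while the $v$-matrix only connects arcs that nearly agree at the other. As a result, their entries vary slowly with $(s,p)$, apart from explicit phases. Averaging over $p$ (or over $s$) confines the trace to quadruples of arcs whose rotation angles (or lengths) have a small alternating sum. In Section \ref{kernels}, we show that such quadruples are rare and that the matrix entries cannot concentrate on them. Section \ref{count} deduces Theorem \ref{main}.

\subsection{Notation}

Implied constants may depend on $\Gamma$, on fixed cutoff functions, on a small $\epsilon>0$, and on a large $N$. A quantity is \emph{negligible} if it is $\OO(T^{-N})$ for every $N$. We give $\C$ the Lebesgue measure and the inner product $\langle k,x\rangle=\Re(\bar kx)$, and $\avg$ denotes a mean value. For a disc $D$, the concentric disc of twice the radius is $2D$.

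We combine the two frequencies into $\omega=s-ip$ and put
\[
\chi_\omega(z)=|z|^{2is}(z/|z|)^{2p}=\exp\big(2i\,\Re(\omega\log z)\big)\qquad(z\in\C^\times).
\]
This character is even, and its value at the larger eigenvalue of $\gamma$ is $e^{is\ell(\gamma)+ip\hol(\gamma)}$.

\section{Background on Trace Formulas, Lattice Counts, and Oscillatory Integrals}

\subsection{The trace formula bound}

The non-trivial irreducible unitary representations of $G$ are the principal series $\pi_{ir,n}$, with $r\in\R$ and $n\in\Z$, and the complementary series $\pi_{\nu,0}$, with $0<\nu<1$. Let $m_\Gamma$ denote multiplicity in $L^2(\Gamma\backslash G)$, and put $\Delta(t,\theta)=e^t+e^{-t}-2\cos\theta$. We use the trace formula of Lin and Lipnowski \cite{LL22} and the density bound of Dever and Mili\'cevi\'c. Both are stated in \cite[\S2]{DM23}.

\begin{theorem}[Lin--Lipnowski; Dever--Mili\'cevi\'c]\label{trace}
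Let $F$ be smooth and compactly supported on $\R\times\R/2\pi\Z$. Suppose that $F(t,\theta)=F(-t,-\theta)$ and that $F$ vanishes near $t=0$. Then
\[
\sum_{[\gamma]\ne1}\ell(\gamma_0)\,\frac{F(\ell(\gamma),\hol(\gamma))}{\Delta(\ell(\gamma),\hol(\gamma))}
=\frac12\iint\Delta F\,\frac{dt\,d\theta}{2\pi}+\sum_{\pi_{\nu,n}}m_\Gamma(\pi_{\nu,n})\iint Fe^{\nu t+in\theta}\,\frac{dt\,d\theta}{2\pi}.
\]
Moreover, $\sum_{|r-R|\le1}m_\Gamma(\pi_{ir,n})\ll1+R^2+n^2$ for all $R\in\R$ and $n\in\Z$.
\end{theorem}

Define $d\mu_\Gamma=(e^{2t}+\sum_je^{(1+\nu_j)t})\,dt\,d\theta/2\pi$ and
\[
E_L(s,p)=S_L(s,p)-\iint W(t-L)e^{ist+ip\theta}\,d\mu_\Gamma.
\]

\begin{lemma}\label{spectral}
For $L\ge2$, we have $E_L(s,p)\ll X(1+s^2+p^2)$.
\end{lemma}

\begin{proof}
Take $F=\Delta(t,\theta)W(t-L)e^{ist+ip\theta}$ for $t>0$, extended evenly. The geometric side is $S_L(s,p)$. On the support of $W(t-L)$, we have $\Delta^2=e^{2t}+\OO(X)$ and $\Delta\cdot(e^{\nu_jt}+e^{-\nu_jt})=e^{(1+\nu_j)t}+\OO(X)$. Hence the first integral and the complementary series give the integral against $\mu_\Gamma$, up to $\OO(X)$. By integration by parts, each copy of $\pi_{ir,n}$ contributes $\OO\big(X\sum_\pm(1+|r\pm s|+|n\pm p|)^{-N}\big)$. We sum this using the density bound.
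\end{proof}

\subsection{Blocks of lattice elements}

For $g\in G$, choose a representative $\left(\begin{smallmatrix}a_g&b_g\\c_g&d_g\end{smallmatrix}\right)$ of determinant one. If $a_g\ne0$, put $x_g=c_g/a_g$ and $y_g=b_g/a_g$, so that
\begin{equation}\label{bruhat}
g=\bar n(x_g)\begin{pmatrix}a_g&0\\0&a_g^{-1}\end{pmatrix}n(y_g),\qquad
\bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad n(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix}.
\end{equation}
Fix an absolute constant $0<c_0\le1/100$, small enough for the proof of Lemma \ref{L4}. A \emph{translate} of $\Gamma$ is a set $o\Gamma o'$ with $o,o'\in G$. A \emph{block of size $R$} is a subset of a translate on which
\[
|x_g|\le c_0,\qquad |y_g|\le c_0,\qquad R/8\le|a_g|^2\le8R.
\]
The transpose of $g$ is the conjugate of $g^{-1}$ by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. So transposition maps blocks to blocks, and it exchanges $x_g$ and $y_g$.

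\begin{lemma}\label{lattice}
\textup{(a)} Every translate contains $\OO((AD+BC)^2)$ elements with $|a_g|\le A$, $|b_g|\le B$, $|c_g|\le C$, and $|d_g|\le D$, uniformly in the translate.

\textup{(b)} In a block of size $R\ge1$, every disc of radius $1/R$ contains $x_g$ for $\OO(1)$ elements $g$, and likewise for $y_g$. In particular, the block has $\OO(R^2)$ elements.
\end{lemma}

\begin{proof}
(a) Put $Q^2=AD+BC$. There are no such elements if $Q<1$. Otherwise, enlarge $C$ and $D$ so that $AD=BC=Q^2$. Multiplying on both sides by diagonal matrices changes the translate and reduces us to $A=B=C=D=Q$. Let $j\in\mathbb{H}^3$ be the point fixed by $\mathrm{PSU}_2$. If $o\gamma o'$ has entries bounded by $Q$, then $\gamma o'j$ lies within distance $2\log Q+\OO(1)$ of $o^{-1}j$. This ball has volume $\OO(Q^4)$, and all orbits of $\Gamma$ are uniformly separated.

(b) If $|x_g-x_0|\le1/R$, then $\bar n(-x_0)g$ has top row $\OO(R^{1/2})$ and bottom row $\OO(R^{-1/2})$, so (a) applies. The claim for $y_g$ follows by transposition.
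\end{proof}

\subsection{Oscillatory integrals}

We use integration by parts in the following form. Let $\psi$ be supported in the unit disc, with derivatives of order $j$ of size $\OO(J^j)$, where $J\ge1$. Suppose that on this support a real phase $\phi$ has $|\nabla\phi|\gg\lambda$ and all derivatives of positive order $\OO(\lambda)$. Then
\begin{equation}\label{ibp}
\int\psi\,e^{i\phi}\ll(J/\lambda)^N.
\end{equation}
Our phases are real parts of holomorphic functions, so Cauchy's estimates will supply the bounds for higher derivatives. We also need \cite[Theorem 1.1]{Hor73}.

\begin{theorem}[H\"ormander]\label{hormander}
Let $\psi\in C_c^\infty(\R^n\times\R^n)$. Let $\phi$ be real and smooth, with $\det(\partial^2\phi/\partial z\,\partial e)\ne0$ on the support of $\psi$. For $\lambda\ge1$, $q\ge2$, and $1/q+1/q'=1$,
\[
\Big\|\int e^{i\lambda\phi(z,e)}\psi(z,e)b(e)\,de\Big\|_{L^q(dz)}\ll\lambda^{-n/q}\|b\|_{q'}.
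\]
The constant depends only on a compact set containing the support, a lower bound for the absolute value of the determinant, and bounds for finitely many derivatives of $\phi$ and $\psi$.
\end{theorem}

\section{Factorization of Closed Geodesics}\label{factor}

Until the end of Section \ref{cancel}, let $T$ and $K$ be as in Theorem \ref{moment}. We may assume that $T$ is large. Define $U$, $V$, and $H$ by
\begin{equation}\label{params}
X=T^2UV,\qquad V=KU,\qquad H=K^2U/T=KV/T.
\end{equation}
Then $H^2=K^3X/T^4$, and the definition of $K$ says that $T^2H^5=K^{-4}$. The range of $T$ gives $1\le K\le T^{12/161}$ and $U\ge T^{9/23}$. We will use only the consequences
\begin{equation}\label{sizes}
T^2H^5=K^{-4},\qquad H\le T^{-2/5},\qquad K^4\le T^{1/3}\le U\le V.
\end{equation}

For $g\in G$, define
\[
q_g(y,x)=\begin{pmatrix}1&y\end{pmatrix}g\begin{pmatrix}1\\x\end{pmatrix}=a_g+b_gx+c_gy+d_gxy.
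\]
A \emph{model sum} is a sum of the form
\begin{equation}\label{model}
\Sigma(\omega)=\sum_{w\in\cW}\sum_{u\in\cU}\sum_{m\in\cM}\sum_{v\in\cV}\alpha_w\alpha_u\alpha_m\alpha_v\,\chi_\omega\big(a_wa_m\,q_u(y_w,x_m)\,q_v(x_w,y_m)\big).
\end{equation}
Here $\cW,\cU,\cM,\cV$ are blocks of sizes $T,U,T,V$. Each block has its own coefficients $\alpha$, which are bounded by $1$ and \emph{do not depend on $\omega$}.

\begin{prop}\label{reduction}
There are a family of model sums $\Sigma_\iota$ and a probability measure $d\iota$, both independent of $\omega$, such that
\[
S_L(s,p)\ll\int|\Sigma_\iota(\omega)|\,d\iota\qquad\text{for all }|\omega|\le4T.
\]
\end{prop}

\begin{proof}
We first unfold the sum, then show that the resulting weight is smooth, and finally separate the variables.

\emph{Unfolding.} Let $\mathbf a(t)=\diag(e^{t/2},e^{-t/2})$, and let $M$ be the group of diagonal unitary elements of $G$. Fix a small right-$M$-invariant neighborhood $\mathcal O$ of $M$. Since $\Gamma\backslash G$ is compact, there are finitely many $o_j\in G$ and right-$M$-invariant functions $0\le\rho_j\in C_c^\infty(\mathcal O)$ with
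\begin{equation}\label{partition}
\sum_j\sum_{\delta\in\Gamma}\rho_j(o_j^{-1}\delta^{-1}g)=1\qquad(g\in G).
\end{equation}
For loxodromic or hyperbolic $g$, choose $f_g$ with $f_g^{-1}gf_g\in\mathbf a(\ell(g))M$. The centralizer of $\gamma$ in $\Gamma$ is generated by $\gamma_0$. Integrating \eqref{partition} over $f_\gamma\mathbf a(\tau)$, $0\le\tau\le\ell(\gamma_0)$, therefore gives
\[
\ell(\gamma_0)=\sum_{j_0}\sum_{\gamma'\in[\gamma]}\int_\R\rho_{j_0}\big(o_{j_0}^{-1}f_{\gamma'}\mathbf a(\tau)\big)\,d\tau.
\]
Let $(R_1,R_2,R_3,R_4)=(T,U,T,V)$, $t_0=0$, and $t_i=\log(R_1\cdots R_i)$. For $i=1,2,3$, insert \eqref{partition} at $f_{\gamma'}\mathbf a(\tau+t_i)$, with summation variables $j_i$ and $\delta_i$. Put $\delta_0=1$, $\delta_4=\gamma'$, $j_4=j_0$, and $g_i=o_{j_{i-1}}^{-1}\delta_{i-1}^{-1}\delta_io_{j_i}$. The $g_i$ run independently over four translates of $\Gamma$, subject only to $g:=g_1g_2g_3g_4\ne1$. Thus $S_L(s,p)$ is a sum of $\OO(1)$ expressions
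\begin{equation}\label{unfolded}
\sum_{g_1,\dots,g_4}\Omega(g_1,\dots,g_4)\,e^{is\ell(g)+ip\hol(g)},\qquad
\Omega=W(\ell(g)-L)\int_\R\prod_{i=0}^3\rho_{j_i}(f_i)\,d\tau,
\end{equation}
where $f_i=(g_1\cdots g_i)^{-1}f_g\mathbf a(\tau+t_i)$. The formula for $\Omega$ also makes sense for elements $g_i$ outside the translates.

We use the coordinates $x_i=x_{g_i}$, $y_i=y_{g_i}$, and $z_i=a_{g_i}^2/R_i$. By construction,
\begin{equation}\label{frames}
g_i=f_{i-1}\mathbf a(\log R_i)f_i^{-1}\quad(i\le3),\qquad g_4\in f_3\,\mathbf a(\log V+\ell(g)-L)Mf_0^{-1}.
\end{equation}
If $\Omega\ne0$, then $|\ell(g)-L|\le1$ and all $f_i$ lie in $\mathcal O$ for some $\tau$. For $\mathcal O$ small and $T$ large, this forces $|x_i|,|y_i|\le c_0/2$ and $1/4\le|z_i|\le4$. So $\Omega$ is supported in a fixed compact subset of the interior of
\[
\mathcal K=\{|x_i|,|y_i|\le c_0,\ 1/8\le|z_i|\le8\}\subset\C^{12},
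\]
and we may restrict each $g_i$ to a block of size $R_i$.

\emph{Smoothness.} On $\mathcal K$, write
\[
g_i=a_{g_i}N_i,\qquad N_i=\begin{pmatrix}1&y_i\\x_i&x_iy_i+\varepsilon_i\end{pmatrix},\qquad\varepsilon_i=\frac1{R_iz_i}.
\]
If all $\varepsilon_i$ are replaced by $0$, each cyclic product of the $N_i$ has rank one and eigenvalues $0$ and $\prod_{i\bmod4}(1+y_ix_{i+1})\neq0$. So for small $\varepsilon$, their common larger eigenvalue $\Lambda$ and their eigenlines are holomorphic in $(x,y,\varepsilon)$. The columns of $f_i$ are eigenvectors of the cyclic product beginning with $g_{i+1}$. Hence $f_i=E_i\diag(\kappa_i,\kappa_i^{-1})$, where $E_i$ is holomorphic in $(x,y,\varepsilon)$ and has first column $\binom1{\xi_i}$. Taking $f_g=E_0$ and using \eqref{frames}, we find
\[
|\kappa_0|^2=e^\tau,\qquad|\kappa_{i-1}/\kappa_i|^2=|z_i|\,|1+y_i\xi_i|^2,\qquad e^{\ell(g)-L}=|z_1z_2z_3z_4|\,|\Lambda|^2.
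\]
Since $\rho_j$ is right-$M$-invariant, only the absolute values of the $\kappa_i$ matter. Thus $\Omega$ is smooth on $\mathcal K$, with derivatives bounded independently of $X$ and $T$.

\emph{Separation of variables.} Put $w=g_1$, $u=g_2$, $m=g_3$, and let $v$ be the transpose of $g_4$. Let $\Lambda_0$ be obtained from $\Lambda$ by setting $\varepsilon_1=\varepsilon_3=0$. It is the trace of a matrix of rank one, namely
\[
\Lambda_0=\frac{q_u(y_w,x_m)\,q_v(x_w,y_m)}{a_ua_v}.
\]
The larger eigenvalue of $g$ is $\pm a_wa_ua_ma_v\Lambda$. So the summand in \eqref{unfolded} is the character in \eqref{model}, multiplied by $\Omega\cdot\chi_\omega(\Lambda/\Lambda_0)$. As $R_1=R_3=T$, the function $\log(\Lambda/\Lambda_0)$ and its derivatives are $\OO(1/T)$ on $\mathcal K$. Therefore $\Omega\cdot\chi_\omega(\Lambda/\Lambda_0)$ has bounded derivatives, uniformly for $|\omega|\le4T$. Its Fourier transform at $\zeta\in\C^{12}$ is then $\OO((1+|\zeta|)^{-25})$, uniformly in $\omega$. Each additive character of $\C^{12}$ factors as $\alpha_w\alpha_u\alpha_m\alpha_v$, and Fourier inversion completes the proof.
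\end{proof}

\section{Kernels and Cycles}\label{kernels}

Fix a model sum and suppose that $T/2\le|\omega|\le4T$. We state Lemmas \ref{sampling}, \ref{kernel}, and \ref{L4} for the data $(\cU,U,y_w,x_m)$. They hold equally for $(\cV,V,x_w,y_m)$, as we see by transposing $\cW$ and $\cM$.

For $u\in\cU$ and $|x|\le1$, we have
\begin{equation}\label{q-factor}
q_u(y,x)=a_u(1+y_ux)(1+y\,u(x)),\qquad u(x):=x_u+\frac{x}{a_u^2(1+y_ux)}.
\end{equation}
The M\"obius map $u(x)$ satisfies $u(x)=x_u+\OO(1/U)$ and $|u'(x)|\asymp1/U$.

\subsection{A local large sieve}

The first lemma replaces the points $x_m$ by a continuous variable and removes the coefficients $\alpha_u$.

\begin{lemma}\label{sampling}
Let $1\le J\le T^{3/5}/U$, and let $D$ be a disc of radius $c_0/(2J)$ with center in $\{|x|\le c_0\}$. For $b\in\C^{\cW}$, put $f_u(x)=\sum_wb_w\chi_\omega(q_u(y_w,x))$. Then
\[
\sum_{m:\,x_m\in D}\Big|\sum_u\alpha_uf_u(x_m)\Big|^2\ll T^2\sum_u\int_{2D}|f_u(x)|^2\,dx+T^{-N}\|b\|_2^2.
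\]
\end{lemma}

\begin{proof}
Assume $\|b\|_2=1$, and put $F=\sum_u\alpha_uf_u$. Let $0\le\psi\le1$ be equal to $1$ on $D$ and supported in $2D$, with derivatives of order $j$ of size $\OO(J^j)$. The phases occurring in $F$ have derivatives $\OO(T)$. By \eqref{ibp}, the Fourier transform of $\psi F$ has negligible $L^1$ norm outside a disc of radius $\OO(T)$. Hence $\psi F$ agrees with $(\psi F)*\varphi_T$ up to a negligible error, where $\varphi_T(x)=T^2\varphi(Tx)$ for a fixed Schwartz function $\varphi$. Lemma \ref{lattice}(b) gives $\sum_m|\varphi_T(x_m-x)|\ll T^2$. By Cauchy--Schwarz,
\[
\sum_{m:\,x_m\in D}|F(x_m)|^2\ll T^2\int\psi^2|F|^2+T^{-N}.
\]
Now expand $|F|^2$. By \eqref{q-factor}, for $|x|\le1$,
\[
\frac{\partial}{\partial x}\log\frac{q_{u_1}(y_w,x)}{q_{u_2}(y_{w'},x)}=\frac{y_{u_1}-y_{u_2}}{(1+y_{u_1}x)(1+y_{u_2}x)}+\OO(1/U).
\]
If $|y_{u_1}-y_{u_2}|\ge C/U$ for a large constant $C$, then \eqref{ibp} applies with $\lambda\gg T/U\ge JT^{2/5}$, and $\int\psi^2f_{u_1}\overline{f_{u_2}}$ is negligible. For each $u_1$, only $\OO(1)$ elements $u_2$ remain, by Lemma \ref{lattice}(b). For these we use $2|f_{u_1}f_{u_2}|\le|f_{u_1}|^2+|f_{u_2}|^2$.
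\end{proof}

\subsection{The kernels}

Fix a smooth $\eta\ge0$ that equals $1$ on $|x|\le2c_0$ and is supported in $|x|\le3c_0$. For $k\in\C$ and $|y|,|y'|\le2c_0$, define
\begin{equation}\label{A-def}
A_k(y,y')=\frac1{U^2}\sum_{u\in\cU}\int\eta(x)e^{i\langle k,x\rangle}\chi_\omega\Big(\frac{q_u(y,x)}{q_u(y',x)}\Big)\,dx.
\end{equation}
Define $B_l$ for $l\in\C$ by the same formula with $(\cV,V,l)$ in place of $(\cU,U,k)$.

\begin{lemma}\label{kernel}
\textup{(a)} There is a function $\sigma_k\ll1$, supported in $|\xi|\le2c_0$ and independent of $\omega$, such that
\[
A_k(y,y')=\int\sigma_k(\xi)\,\chi_\omega\Big(\frac{1+y\xi}{1+y'\xi}\Big)\,d\xi.
\]

\textup{(b)} The matrix $(A_k(y_w,y_{w'}))_{w,w'\in\cW}$ has operator norm $\OO(1)$.

\textup{(c)} If $|k|\ge T^\epsilon$, then $A_k(y,y')$ is negligible unless $|y-y'|\asymp|k|U/T$.
\end{lemma}

\begin{proof}
(a) Use \eqref{q-factor} and substitute $\xi=u(x)$. The Jacobian $|u'(x)|^{-2}$ is $\OO(U^2)$. The images of the support of $\eta$ have bounded overlap, by Lemma \ref{lattice}(b).

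(b) By (a) and Cauchy--Schwarz, it suffices to show that $\int\eta(\xi)|\sum_wb_w\chi_\omega(1+y_w\xi)|^2\,d\xi\ll\|b\|_2^2$. We have
\begin{equation}\label{derivative}
\frac{\partial}{\partial\xi}\log\frac{1+y\xi}{1+y'\xi}=\frac{y-y'}{(1+y\xi)(1+y'\xi)}.
\end{equation}
So by \eqref{ibp}, the coefficients of this Hermitian form are $\OO((1+T|y_w-y_{w'}|)^{-3})$. Its row sums are bounded by Lemma \ref{lattice}(b), and Schur's test applies.

(c) By \eqref{derivative}, the phase of the character in \eqref{A-def} has gradient of size $\asymp T|y-y'|/U$, and its higher derivatives obey the same upper bound. Unless this size is comparable to $|k|$, we may apply \eqref{ibp} with $\lambda=|k|+T|y-y'|/U$.
\end{proof}

There are $\OO(T^4h^2)$ pairs with $|y_w-y_{w'}|\asymp h$. By (b), the squares of the matrix entries sum to $\OO(T^2)$. The next lemma gives the fourth moment that the entries would have if this mass were spread evenly.

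\begin{lemma}\label{L4}
For $T^{-2/3}\le h\le T^{-2/5}$ and all $k$,
\[
\sum_{w,w':\ |y_w-y_{w'}|\asymp h}|A_k(y_w,y_{w'})|^4\ll T^\epsilon h^{-2}.
\]
\end{lemma}

\begin{proof}
Square the integral in Lemma \ref{kernel}(a), and pass from $(\xi,\xi')$ to $e=(e_1,e_2)=(\xi+\xi',\xi\xi')$. This map is two-to-one with real Jacobian $|\xi-\xi'|^2$, so
\begin{equation}\label{square}
A_k(y,y')^2=\int b(e)\,\chi_\omega\Big(\frac{1+e_1y+e_2y^2}{1+e_1y'+e_2y'^2}\Big)\,de,\qquad b(e)=\frac{2\sigma_k(\xi)\sigma_k(\xi')}{|\xi-\xi'|^2}.
\end{equation}
Since $|\xi-\xi'|^{2-2q'}$ is locally integrable for $q'<2$, we have $\|b\|_{q'}\ll1$ for each such $q'$.

Put $y'=y-h\zeta$, where $|\zeta|\asymp1$. The phase in \eqref{square} becomes $2h\Re(\omega\Phi)$, with
\[
\Phi=\zeta\int_0^1\phi(y-\tau h\zeta,e)\,d\tau,\qquad\phi(y,e)=\frac{e_1+2e_2y}{1+e_1y+e_2y^2}.
\]
The complex mixed Hessian of $\Phi$ in $(\zeta,y)$ and $(e_1,e_2)$ has determinant $2\zeta(1+\OO(c_0))+\OO(h)$, where the first implied constant is absolute. We choose $c_0$ so that this is bounded away from zero for large $T$. Up to sign, the real mixed Hessian determinant of $\Re(\omega\Phi/|\omega|)$ is the square of its absolute value.

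Apply Theorem \ref{hormander} with $n=4$, $\lambda=2h|\omega|$, and $q$ slightly larger than $2$. On the region $\mathcal R$ where $|y|,|y'|\le2c_0$ and $|y-y'|\asymp h$, H\"older's inequality then gives
\[
\iint_{\mathcal R}|A_k^2|^2\,dy\,dy'\ll h^2(Th)^{-4+\epsilon}.
\]
The same bound holds with $T^{-|j|}\partial^j(A_k^2)$ in place of $A_k^2$, for any fixed derivative $\partial^j$ in $(y,y')$. Indeed, this operation only inserts a smooth amplitude with bounded derivatives into \eqref{square}. Finally, apply Sobolev's inequality to $A_k^2$ on the ball of radius $1/T$ about each point $(y_w,y_{w'})\in\R^4$. These balls have bounded overlap by Lemma \ref{lattice}(b). The sum is therefore $\ll T^4h^2(Th)^{-4+\epsilon}$.
\end{proof}

\subsection{Counting cycles}

Let $\cC$ be either the unit circle or $\R^\times$. Each is a subgroup of $\C^\times$ containing $-1$. For $h_1,h_2\in[1/T,1]$, put
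\[
h=\max(h_1,h_2),\qquad P=Th_1h_2.
\]
Given $w_1,\dots,w_4\in\cW$, we now write $a_i,x_i,y_i$ for the coordinates of $w_i$. We call the quadruple a \emph{cycle} if
\begin{equation}\label{cycle}
|y_1-y_2|\asymp|y_3-y_4|\asymp h_1,\qquad|x_2-x_3|\asymp|x_1-x_4|\asymp h_2.
\end{equation}
A cycle is \emph{resonant} if, in addition,
\begin{equation}\label{resonant}
\dist\Big(\frac{a_1a_3}{a_2a_4},\,\cC\Big)\ll h.
\end{equation}
The constants in these conditions are arbitrary but fixed.

\begin{lemma}\label{cycles}
The number of resonant cycles with $(w_1,w_2)$ prescribed, or with $(w_3,w_4)$ prescribed, is $\OO(P(1+P)^3h/h_1^2)$. With $(w_1,w_4)$ or $(w_2,w_3)$ prescribed, it is $\OO(P(1+P)^3h/h_2^2)$.
\end{lemma}

\begin{proof}
By relabeling and transposition, it suffices to prescribe $(w_1,w_2)$. We first count the possible values of $g=w_4w_3^{-1}$, which lies in a fixed conjugate of $\Gamma$. By \eqref{bruhat},
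\[
\bar n(-x_1)\,g\,\bar n(x_2)=\bar n(x_4-x_1)\begin{pmatrix}a_4/a_3&a_3a_4(y_4-y_3)\\0&a_3/a_4\end{pmatrix}\bar n(x_2-x_3).
\]
The upper right entry is $\pm b_g$, so $|b_g|\asymp Th_1$. The diagonal entries are $\OO(1+P)$, and the lower left entry is $\OO(h_2(1+P))$. By Lemma \ref{lattice}(a), there are $\OO((1+P)^4)$ choices of $g$.

Now fix $g$, so that $w_3$ determines $w_4$. Comparing upper left entries in $w_4=gw_3$ gives
\[
z:=a_g+b_gx_3=\pm a_4/a_3.
\]
Thus $|z|\asymp1$. By \eqref{cycle}, $z$ lies within $\OO(P)$ of $a_g+b_gx_2$. By \eqref{resonant}, it lies within $\OO(h)$ of the fixed line or circle $(a_1/a_2)\cC$. Since $h_1\le h\le\min(1,P)$, the set of such $z$ is covered by $\OO(\min(1,P)h/h_1^2)$ discs of radius $h_1$. Each of these discs confines $x_3$ to a disc of radius $\OO(1/T)$, and so allows $\OO(1)$ choices of $w_3$. Multiplying the two counts proves the lemma.
\end{proof}

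\section{Cancellation in Holonomy Character Sums}\label{cancel}

Fix a smooth $\varphi\ge0$ that equals $1$ on $1\le|t|\le2$ and is supported in $1/2\le|t|\le3$. We treat the two averages in Theorem \ref{moment} together, by letting $\E$ denote either
\[
\E F=\frac1T\sum_{p\in\Z}\varphi\Big(\frac pT\Big)F(s_0-ip)\qquad\text{or}\qquad\E F=\frac1T\int_\R\varphi\Big(\frac sT\Big)F(s-ip_0)\,ds.
\]
Both have mass $\OO(1)$ and are supported in $T/2\le|\omega|\le4T$. Let $\cC=\R^\times$ in the first case, and let $\cC$ be the unit circle in the second. Poisson summation and the decay of $\hat\varphi$ give
\begin{equation}\label{detect}
\E\,\chi_\omega(z)\ll\big(1+T\dist(z,\cC)\big)^{-N}\qquad(|z|\asymp1).
\end{equation}

Put $\beta_w=\alpha_w\chi_\omega(a_w)$, and define
\begin{equation}\label{Theta-def}
\Theta(k,l)=\sum_{w_1,\dots,w_4\in\cW}\beta_{w_1}\overline{\beta_{w_2}}\beta_{w_3}\overline{\beta_{w_4}}\;A_k(y_1,y_2)\,\overline{B_l(x_2,x_3)}\;\overline{A_k(y_4,y_3)}\,B_l(x_1,x_4).
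\end{equation}

\begin{prop}\label{Theta}
We have $\Theta(k,l)\ll T^2$ for all $k,l$. If $T^\epsilon\le|k|\le K^2$ and $T^\epsilon\le|l|\le K$, then
\[
\E\,\Theta(k,l)\ll T^{2+\epsilon}K^{-4}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{kernel}(b), $\Theta$ is the trace of a product of matrices of bounded norm and of size $\OO(T^2)$. This gives the first bound.

For the second, take $h_1=|k|U/T$ and $h_2=|l|V/T$, with $h$ and $P$ as in Lemma \ref{cycles}. By \eqref{params} and \eqref{sizes}, both $h_i$ lie in $[U/T,H]\subseteq[T^{-2/3},T^{-2/5}]$. By Lemma \ref{kernel}(c), the quadruples that are not cycles contribute negligibly.

For a cycle, insert Lemma \ref{kernel}(a) for each of the four kernels. The corresponding term of \eqref{Theta-def} becomes an integral of $\chi_\omega(z)$ against a bounded function on a bounded subset of $\C^4$. Neither this function nor $z$ depends on $\omega$, and
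\[
z=\frac{a_1a_3}{a_2a_4}\,(1+\OO(h)).
\]
Since $Th\ge T^{1/3}$, it follows from \eqref{detect} that the average of this term is negligible unless the cycle is resonant.

For the resonant cycles, we fix $\omega$ and take absolute values. By Lemmas \ref{L4} and \ref{cycles}, the fourth power of either factor $A_k$ sums over these cycles to $\OO(T^\epsilon P(1+P)^3h/h_1^4)$. For either factor $B_l$, the same holds with $h_2$ in place of $h_1$. H\"older's inequality bounds the total by a constant times
\[
T^\epsilon\frac{P(1+P)^3h}{h_1^2h_2^2}=T^{2+\epsilon}\frac{(1+P)^3h}{P}\ll T^{2+\epsilon}\Big(P^2h+\frac hP\Big).
\]
By \eqref{sizes}, we have $P^2h\le T^2H^5=K^{-4}$ and $h/P=1/(T\min(h_1,h_2))\le1/U\le K^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
By Proposition \ref{reduction} and Minkowski's inequality, it suffices to prove that $\E|\Sigma|^4\ll T^\epsilon(XT^2/K)^4$ for every model sum. We omit the negligible terms coming from Lemma \ref{sampling}, since it is only applied to vectors of norm $T^{\OO(1)}$.

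Fix a function $\Psi(x)=\int_{|k|\le1}\psi(k)e^{i\langle k,x\rangle}\,dk$, with $\psi$ bounded, such that $\Psi\ge0$ everywhere and $\Psi\ge1$ on the unit disc. A multiple of the squared Fourier transform of the indicator of $\{|k|\le1/2\}$ will do. Put
\[
F_m(w)=\sum_u\alpha_u\chi_\omega(q_u(y_w,x_m)),\qquad C_l(w,w')=\beta_w\overline{\beta_{w'}}B_l(x_w,x_{w'}),
\]
and
\[
Q_l(m,m')=\sum_{w,w'}F_m(w)\,C_l(w,w')\,\overline{F_{m'}(w')}.
\]

\emph{The end $y_m$.} We have $|\Sigma|\le\sum_m|\Sigma_m|$, where
\[
\Sigma_m=\sum_v\alpha_v\sum_w\beta_wF_m(w)\chi_\omega(q_v(x_w,y_m)).
\]
Fix $m$. Apply Lemma \ref{sampling} for the block $\cV$, with $J=K$, $b_w=\beta_wF_m(w)$, and $D$ centered at $y_m$. This is allowed because $KV=HT\le T^{3/5}$. Keeping only one term on the left, we get
\[
|\Sigma_m|^2\ll T^2\sum_v\int\eta(y)\Psi(K(y-y_m))\Big|\sum_wb_w\chi_\omega(q_v(x_w,y))\Big|^2dy\ll T^2V^2\avg_{|l|\le K}|Q_l(m,m)|.
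\]
The second inequality follows by expanding $\Psi$ and the square. Since $\cM$ has $\OO(T^2)$ elements, two applications of Cauchy--Schwarz in $m$ give
\begin{equation}\label{step1}
|\Sigma|^2\ll T^5V^2\avg_{|l|\le K}\Big(\sum_m|Q_l(m,m)|^2\Big)^{1/2}.
\end{equation}

\emph{The end $x_m$.} Cover $\{|x|\le c_0\}$ by discs $D$ of radius $c_0/(2K^2)$, centered in this set, whose doubles have bounded overlap. By positivity,
\[
\sum_m|Q_l(m,m)|^2\le\sum_D\ \sum_{m,m':\,x_m,x_{m'}\in D}|Q_l(m,m')|^2.
\]
Apply Lemma \ref{sampling} for $\cU$, with $J=K^2$, to the sum over $m$. Then take complex conjugates and apply it to the sum over $m'$. We also have
\[
\sum_D1_{2D}(x)1_{2D}(x')\ll\eta(x)\eta(x')\Psi(K^2(x-x')).
\]
Hence $\sum_m|Q_l(m,m)|^2$ is at most a constant times
\[
T^4\sum_{u_1,u_2}\iint\eta(x)\eta(x')\Psi(K^2(x-x'))\Big|\sum_{w,w'}C_l(w,w')\,\chi_\omega\Big(\frac{q_{u_1}(y_w,x)}{q_{u_2}(y_{w'},x')}\Big)\Big|^2dx\,dx'.
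\]
Expand $\Psi$ and the square, writing $(w,w')=(w_1,w_4)$ in the inner sum and $(w,w')=(w_2,w_3)$ in its conjugate. The variables $(u_1,x)$ produce $U^2A_k(y_1,y_2)$, and the variables $(u_2,x')$ produce $U^2\overline{A_k(y_4,y_3)}$. Therefore
\begin{equation}\label{step2}
\sum_m|Q_l(m,m)|^2\ll\frac{T^4U^4}{K^4}\int_{|k|\le K^2}\psi(k/K^2)\,\Theta(k,l)\,dk,
\end{equation}
where the right side is real and non-negative.

\emph{The average.} We apply $\E$ to \eqref{step2} before taking any absolute values. Together with \eqref{step1} and Minkowski's inequality, this gives
\[
\big(\E|\Sigma|^4\big)^{1/2}\ll T^7U^2V^2\avg_{|l|\le K}\Big(\avg_{|k|\le K^2}|\E\,\Theta(k,l)|\Big)^{1/2}.
\]
The values $|l|<T^\epsilon$ make up a proportion at most $T^{2\epsilon}K^{-2}$ of the outer average. The values $|k|<T^\epsilon$ make up a proportion at most $T^{2\epsilon}K^{-4}$ of the inner one. On these we use the first bound of Proposition \ref{Theta}, and elsewhere the second. We conclude that
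\[
\big(\E|\Sigma|^4\big)^{1/2}\ll T^{8+2\epsilon}U^2V^2K^{-2}=T^{2\epsilon}(XT^2/K)^2.\qedhere
\]
\end{proof}

\section{Count of Geodesics by Length and Holonomy}\label{count}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $W\ge0$ with $\sum_{L\in\Z}W(t-L)=1$. For an integer $L\ge2$, let $\mathcal D_L$ be the signed measure
\[
\mathcal D_L=W(t-L)\Big(\sum_{[\gamma]\ne1}\ell(\gamma_0)\,\delta_{(\ell(\gamma),\hol(\gamma))}-\mu_\Gamma\Big).
\]
Its Fourier transform is $E_L(s,p)$. We claim that
\begin{equation}\label{discrepancy}
\mathcal D_L(I'\times I)\ll X^{88/53+\epsilon}
\end{equation}
for all intervals $I'\subseteq[L-1,L+1]$ and $I\subseteq\R/2\pi\Z$.

Put $T_0=X^{18/53}$. Enlarge or shrink $I'$ and $I$ by $1/T_0$ at each end, and convolve their indicators with a smooth non-negative bump of mass one supported in $[-1/T_0,1/T_0]$. This gives product functions $F_-\le1_{I'\times I}\le F_+$ with
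\[
\iint(F_+-F_-)W(t-L)\,d\mu_\Gamma\ll X^2/T_0=X^{88/53}.
\]
It therefore suffices to bound $\iint F_\pm\,d\mathcal D_L$. By Fourier inversion,
\[
\iint F_\pm\,d\mathcal D_L\ll\sum_{p\in\Z}\int_\R\frac{|E_L(s,p)|}{(1+|s|)(1+|p|)}\Big(1+\frac{|s|+|p|}{T_0}\Big)^{-N}ds.
\]

We split according to the size of $\max(|s|,|p|)$. Where it is at most $X^{5/16}$, Lemma \ref{spectral} gives a contribution $\OO(X^{13/8}\log^2X)$, and $13/8<88/53$. Where it exceeds $X^{7/20}$, the same lemma gives $\OO(1)$ for large $N$, because $7/20>18/53$.

The rest is covered by $\OO(\log X)$ regions $T\le\max(|s|,|p|)\le2T$ with $X^{5/16}\le T\le X^{7/20}$. There $E_L=S_L+\OO(1)$, since the integral against $\mu_\Gamma$ vanishes for $p\ne0$ and decays rapidly in $s$. On the part where $|p|\ge T$, we fix $s$ and apply H\"older's inequality and Theorem \ref{moment} to the sum over $p$. On the part where $|s|\ge T$, we fix $p$ and do the same for the integral over $s$. In either case the remaining variable costs a factor $\log X$. Each region thus contributes
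\[
\ll X^\epsilon\,\frac{XT^2}{K}\Big(1+\frac T{T_0}\Big)^{-N}=X^{\frac{28}{23}+\epsilon}\,T^{\frac{30}{23}}\Big(1+\frac T{T_0}\Big)^{-N}\ll X^{\frac{28}{23}+\epsilon}\,T_0^{\frac{30}{23}}=X^{\frac{88}{53}+\epsilon}.
\]
This proves \eqref{discrepancy}.

Summing \eqref{discrepancy} over the partition of unity gives, for every real $L\ge2$,
\[
\sum_{\substack{\ell(\gamma)\le L\\ \hol(\gamma)\in I}}\ell(\gamma_0)=\mu_\Gamma([2,L]\times I)+\OO\big(e^{(\frac{88}{53}+\epsilon)L}\big).
\]
A non-primitive class in this sum is a power of one of the $\OO(e^L)$ primitive classes of length at most $L/2$. So the non-primitive classes contribute $\OO(Le^L)$. After discarding them, we remove the weight $\ell(\gamma)$ by partial summation.
\end{proof}

Corollary \ref{shrinking} follows by taking $\epsilon<\delta$, since $\Ei_\Gamma(L)\sim e^{2L}/2L$.

\section{Arithmetic Example}\label{example}

Let $F$ be an imaginary quadratic field. The elements of norm one in an order of a division quaternion algebra over $F$ give a co-compact lattice in $\PSL$. Let $\Gamma$ be a torsion-free subgroup of finite index.

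\begin{prop}
For this $\Gamma$, Theorem \ref{main} is false with any exponent smaller than $3/2$ in place of $88/53$.
\end{prop}

\begin{proof}
The trace of any $\gamma\in\Gamma$ is an integer of $F$. Its imaginary part is therefore either zero or at least $\sqrt3/2$ in absolute value. That absolute value equals $2\sinh(\ell(\gamma)/2)\,|\sin(\hol(\gamma)/2)|$. If $\ell(\gamma)\le L$ and $\hol(\gamma)\in I=(0,e^{-L/2}]$, it lies in $(0,1/2]$, which is impossible. Hence $\pi_\Gamma(L,I)=0$, whereas $|I|\Ei_\Gamma(L)\asymp e^{3L/2}/L$ for large $L$.
\end{proof}

\end{document}
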